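# Residue fields in tensor triangular geometry: uniqueness in every characteristic, and non-existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Balmer's "nerves of steel" conjecture for all Schur-finite rigid tensor triangulated categories, in any characteristic. In particular it holds for perfect modules over every $\mathbb E_\infty$-ring spectrum. We then determine exactly which points of the stable homotopy category, and of the stable module category of a finite group over a perfect field, have a tensor triangular residue field. For a finite group only finitely many points do. Finally, we compute the homological residue fields of elementary abelian groups at general closed points in terms of higher Verlinde categories.

## 1. Introduction

A *tt-category* will mean an essentially small rigid tensor triangulated category, and a *tt-functor* an exact symmetric monoidal functor. There are two notions of residue field at a prime $\mathcal P$ of a tt-category $\mathcal K$.

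* A *tt-field* is a nonzero tt-category in which $X\otimes-$ is faithful for every $X\neq0$ [B1, §4.3]. A *tt-residue field* at $\mathcal P$ is a tt-functor to a tt-field whose kernel on objects is $\mathcal P$. The definition of tt-field in [BKS] is more restrictive, so our non-existence results apply to it too.
* Let $\operatorname{mod}\mathcal K$ be the abelian category of finitely presented functors $\mathcal K^{op}\to\mathrm{Ab}$. A *homological prime* is a maximal proper Serre $\otimes$-ideal $\mathcal B$ of it. Its *homological residue field* is $H_{\mathcal B}\colon\mathcal K\to\operatorname{mod}\mathcal K/\mathcal B$, and $\mathcal B$ *lies over* the prime $\ker H_{\mathcal B}$ [BKS, B3].

Cameron and Stevenson [CS] describe the second kind in terms of the first, and point out that the first was not known to exist. We address three questions. Is the homological residue field at a point unique? Does a tt-residue field exist? If it does not, what is the homological residue field?

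### Previous results

*Uniqueness.* Balmer [B3] showed that every prime has a homological prime over it, and checked uniqueness in many examples. Uniqueness in general became known as the nerves of steel conjecture. It was disproved by Barthel, Hyslop and Ramzi [BHR], and again by Coulembier [C2]. The best general positive result is due to Hyslop [H]: it holds for Schur-finite categories that are **rational** and have a symmetric monoidal enhancement. Work in progress of Burklund and of Chedalavada on the unit-generated case of finite height is announced in [BHR].

*Existence.* Hyslop's categories have tt-residue fields. In [BHR] there is an example separating the two definitions of tt-field, in which existence fails for the more restrictive one. That paper also shows that residue functors cannot always be $\mathbb E_\infty$-monoidal. This does not decide existence for homotopy categories, as Morava $K$-theory at odd primes shows. The usual candidates, $K(n)$ at the prime $2$ and $\pi$-points of finite groups, are known not to be symmetric monoidal in general [BKS, BC].

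*Computation.* For elementary abelian groups, [CS] treats the restricted Lie coproduct, for which $\pi$-points are monoidal, rather than the group coproduct.

### New results

Let $p$ be a prime or $0$, with $\mathbb Z_{(0)}=\mathbb Q$. Call an object $X$ of a $\mathbb Z_{(p)}$-linear symmetric monoidal category *Schur-finite* if, for some $n$, a nonzero idempotent of $\mathbb Z_{(p)}\mathfrak S_n$ acts as zero on $X^{\otimes n}$. For $p=0$ this is the usual notion.

The ring $\operatorname{End}_{\mathcal K/\mathcal P}(\mathbf 1)$ is local [B2], so $\mathcal K/\mathcal P$ is $\mathbb Z_{(p)}$-linear, where $p$ is the residue characteristic. We say that $X$ is *Schur-finite at $\mathcal P$* if it is Schur-finite in $\mathcal K/\mathcal P$. We call $\mathcal K$ *enhanced* if it is the homotopy category of a stably $\mathbb E_3$-monoidal $\infty$-category.

**Theorem A.**
1. *If every object of $\mathcal K$ is Schur-finite at $\mathcal P$, then exactly one homological prime lies over $\mathcal P$. No enhancement is needed.*
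2. *If $\mathcal K$ is enhanced, the objects that are Schur-finite at $\mathcal P$ form a thick subcategory. It is closed under tensor products and duals, and contains all invertible objects.*

**Corollary 1.1.** *The nerves of steel conjecture holds for:*
1. *$\operatorname{Perf}(R)$ for every $\mathbb E_\infty$-ring or $\mathbb E_4$-ring $R$, and more generally every enhanced tt-category generated by invertible objects;*
2. *compact modules over every $\mathbb E_\infty$-ring in genuine $G$-spectra, for $G$ finite;*
3. *$D^b(\mathcal C)$ for every symmetric tensor category $\mathcal C$ of moderate growth over a field;*
4. *every $\mathbb Z_{(p)}$-linear tt-category with a conservative tt-functor to some $\operatorname{Perf}(R)$, for example perfect complexes on a quasi-compact algebraic stack over $\mathbb Z_{(p)}$.*

For a nontrivial elementary abelian $p$-subgroup $E$ of a finite group $G$, let $\eta_E$ be the image in $\operatorname{Spc}\operatorname{stmod}(kG)$ of the generic point of $\operatorname{Spc}\operatorname{stmod}(kE)$.

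**Theorem B.**
1. *The category of finite $p$-local spectra has a tt-residue field at $\ker K(n)_*$ if and only if $p$ is odd or $n\in\{0,\infty\}$.*
2. *Let $k$ be a perfect field of characteristic $p>0$. Then $\operatorname{stmod}(kG)$ has a tt-residue field at $\mathcal P$ if and only if $\mathcal P=\eta_E$ for some $E$, where either $p=2$ or $|E|=p$.*

So no other choice of functor or target repairs the defects of $K(n)$ at $2$ and of $\pi$-points.

Let $\mathrm{Ver}_{p^r}$ be the higher Verlinde category of [BEO, C1], and let $V$ be the image in it of the standard representation of $SL_2$.

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p$, and let $E$ be elementary abelian of order $p^r$. Let $a$ be a closed point of $\operatorname{Spc}\operatorname{stmod}(kE)$ that does not come from a proper subgroup. The homological residue field at $a$ is equivalent, as a symmetric monoidal abelian category, to the category of $\operatorname{Sym}(V)$-modules in $\mathrm{Ver}_{p^r}$.*

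One step in the proof of Theorem C is a conjecture of Coulembier and Flake [CF1], recently proved in [O, CF2]; see also [Sh]. We include a short proof of that step but claim no priority for it.

## 2. Schur-finite objects

Put $O=\mathbb Z_{(p)}$. Let $\ell=p$ if $p>0$, and $\ell=2$ if $p=0$. For $m\ge1$, consider the partition
$$\big((\ell-1)m,\ (\ell-1)(m-1),\ \dots,\ \ell-1\big)\quad\text{of}\quad N=(\ell-1)m(m+1)/2 .$$
Its hook lengths have the form $\ell j+s$ with $0\le j<m$ and $0<s<\ell$, so their product is a unit in $O$. Dividing the Young symmetrizer by this product gives an idempotent $\varepsilon_m\in O\mathfrak S_N$. Such idempotents were introduced into homotopy theory by Jeff Smith [R, Appendix C]. We use two standard properties.

* **(E1)** The module $O\mathfrak S_N\varepsilon_m$ is $O$-free of rank $d_m\ge N!/(\ell m)^N\ge(m/6\ell)^N$, by the hook formula. It has defect zero, so its reduction modulo $p$ is absolutely simple.
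* **(E2)** For a free module $W$ over a nonzero commutative $O$-algebra, $\varepsilon_mW^{\otimes N}\neq0$ if and only if $\operatorname{rank}W\ge m$. Indeed, the rank of this summand can be computed over $\mathbb Q$.

Let $X$ be an object of an additive $O$-linear symmetric monoidal category. Write $D_N(X)$ for the image of $O\mathfrak S_N\to\operatorname{End}(X^{\otimes N})$.

**Lemma 2.1.** *The object $X$ is Schur-finite if and only if there is a constant $C$ such that every $D_N(X)$ is generated as an $O$-module by at most $C^N$ elements.*

*Proof.* Suppose the bound holds. By (E1) and Nakayama's lemma, $D_N(X)\varepsilon_m$ is zero or needs $d_m$ generators. It is therefore zero for large $m$.

For the converse we use Latyshev's argument from the theory of polynomial identities [Lat]. A nonzero idempotent has a unit coefficient. Hence for some $n$ a relation $1=\sum_{w\ne1}a_ww$ holds in $D_n(X)$. It also holds on any $n$ of the factors of $X^{\otimes N}$.

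If $\sigma\in\mathfrak S_N$ has a decreasing subsequence of length $n$, the relation expresses $\sigma$ through the permutations obtained by rearranging that subsequence. These are lexicographically smaller. So $D_N(X)$ is spanned by the permutations with no such subsequence.

Given one of these, colour each entry by the length of the longest decreasing subsequence ending there. Each colour class is increasing, so the permutation is determined by the colourings of its positions and of its values. There are therefore at most $n^{2N}$ of them. ∎

**Lemma 2.2.** *Invertible objects are Schur-finite. Schur-finite objects are closed under retracts, duals, tensor products and finite direct sums.*

*Proof.* We use Lemma 2.1, and the fact that a submodule of an $O$-module with $t$ generators needs at most $t$ generators.

If $X$ is invertible, then $\operatorname{End}(X^{\otimes N})$ is commutative, so $D_N(X)$ has at most two generators. Retracts and duals are immediate. The module $D_N(X\otimes Y)$ lies in the image of $D_N(X)\otimes D_N(Y)$. Finally, decompose $(X\oplus Y)^{\otimes N}$ into its $2^N$ summands. Each of the $4^N$ matrix entries of a permutation is zero or lies in the image of $D_i(X)\otimes D_{N-i}(Y)$, where $i$ depends only on the position of the entry. ∎

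We will repeatedly use that an idempotent $e$ is zero exactly when $1-e$ is invertible.

**Lemma 2.3.** *Let $\mathcal K$ be enhanced, and let $\mathcal J$ be a thick $\otimes$-ideal such that $\mathcal K/\mathcal J$ is $O$-linear. The objects that are Schur-finite in $\mathcal K/\mathcal J$ form a thick subcategory.*

*Proof.* By Lemma 2.2, it remains to treat a triangle $X\to Y\to Z\to\Sigma X$ with $X$ and $Z$ Schur-finite. Choose a nonzero idempotent $e$ that kills $(X\oplus Z)^{\otimes n}$ in $\mathcal K/\mathcal J$. Multiply $1-e$ by a unit of $O$ to get $u\in\mathbb Z\mathfrak S_n$.

View $X\to Y$ as a two-step filtered object $\tilde Y$ of the enhancement. Filtered objects are $\mathbb E_3$-monoidal under Day convolution, and so are the underlying-object and total-associated-graded functors. On homotopy categories these structures are symmetric monoidal. So $u$ acts on $\tilde Y^{\otimes n}$, compatibly with both functors.

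Thus the cone of $u$ on $Y^{\otimes n}$ has a finite filtration whose total associated graded is the cone of $u$ on $(X\oplus Z)^{\otimes n}$. The latter lies in $\mathcal J$, hence so does the former. So $e$ kills $Y^{\otimes n}$ in $\mathcal K/\mathcal J$. ∎

Taking $\mathcal J=\mathcal P$ proves Theorem A(2).

## 3. Uniqueness

A *Künneth functor* is a symmetric monoidal homological functor $H\colon\mathcal K\to\mathcal A$, where $\mathcal A$ is abelian with a right exact symmetric tensor product. Its *kernel* is the class of objects it kills. Each $HX$ is dualizable, hence flat. Examples are the Yoneda functor $h\colon\mathcal K\to\operatorname{mod}\mathcal K$ and the functors $H_{\mathcal B}$.

The next lemma is familiar for tensor categories [D].

**Lemma 3.1.** *Let $0\to X'\to X\to X''\to0$ be an exact sequence of flat objects in such a category $\mathcal A$, assumed $O$-linear. An idempotent of $O\mathfrak S_n$ kills $X^{\otimes n}$ if and only if it kills $(X'\oplus X'')^{\otimes n}$.*

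*Proof.* For $S\subseteq\{1,\dots,n\}$, let $F_S\subseteq X^{\otimes n}$ have $X'$ in the positions in $S$ and $X$ elsewhere. Put $F_j=\sum_{|S|=j}F_S$. Right exactness gives an equivariant epimorphism
$$\bigoplus_{|S|=j}X'^{\otimes S}\otimes X''^{\otimes S^c}\longrightarrow F_j/F_{j+1}.$$
For $|T|=j$, the projection $X^{\otimes n}\to X^{\otimes T}\otimes X''^{\otimes T^c}$ kills $F_{j+1}$ and every summand with $S\ne T$. By flatness it is a monomorphism on the summand $S=T$. So the displayed map is an isomorphism. Finally, an idempotent preserving a finite filtration vanishes exactly when it vanishes on the associated graded. ∎

The following swindle is the central step.

**Proposition 3.2.** *Let $H_1,H_2$ be Künneth functors with the same prime kernel $\mathcal P$. Let $f\colon\mathbf 1\to Y$ be a morphism such that $H_1(f)=0$ and $H_2(f)$ is a monomorphism. Then $Y$ is not Schur-finite at $\mathcal P$.*

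*Proof.* For $X\in\mathcal K$, let $I(X)$ be the set of idempotents in the rings $O\mathfrak S_n$, $n\ge1$, that kill $X^{\otimes n}$ in $\mathcal K/\mathcal P$. Both functors factor through $\mathcal K/\mathcal P$ and detect isomorphisms there. Hence they detect the vanishing of idempotents, and $I(X)$ can be computed from either $H_1X$ or $H_2X$.

Let $Y'$ be the cone of $f$. Since $\Sigma f\cong\Sigma\mathbf 1\otimes f$, the hypotheses give short exact sequences
$$0\to H_2\mathbf 1\to H_2Y\to H_2Y'\to0,\qquad 0\to H_1Y\to H_1Y'\to H_1\Sigma\mathbf 1\to0 .$$
We may add the image of any object to the first two terms of either sequence. Lemma 3.1 then gives, for every $Z\in\mathcal K$,
$$I(Y\oplus Z)=I(Y'\oplus\mathbf 1\oplus Z)=I(Y\oplus\Sigma\mathbf 1\oplus\mathbf 1\oplus Z).$$
Iterating, we get for every $n$
$$I(Y)=I\big(Y\oplus(\Sigma\mathbf 1\oplus\mathbf 1)^{\oplus n}\big)\subseteq I(\mathbf 1^{\oplus n}).$$
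But $(\mathbf 1^{\oplus n})^{\otimes n}$ has the regular representation $\bigoplus_{\sigma\in\mathfrak S_n}\mathbf 1$ as an equivariant summand. A nonzero idempotent of $O\mathfrak S_n$ has a unit coefficient, so it does not kill this summand. Hence $I(Y)$ contains no nonzero idempotent. ∎

**Theorem 3.3.** *Suppose every object is Schur-finite at $\mathcal P$. Let $H$ be any Künneth functor with kernel $\mathcal P$, and let $\mathcal B$ be a homological prime over $\mathcal P$. Then $H(f)=0$ implies $H_{\mathcal B}(f)=0$, for every morphism $f$.*

*Proof.* Suppose $H(f)=0$ and $H_{\mathcal B}(f)\ne0$. By rigidity we may assume that $f$ has source $\mathbf 1$. Let $\xi\colon W\to\mathbf 1$ be its fibre.

As in [BKS], consider the objects $M$ of $\operatorname{mod}\mathcal K/\mathcal B$ such that $H_{\mathcal B}(\xi^{\otimes n})\otimes M=0$ for some $n$. They form a Serre $\otimes$-ideal; for an extension, add the exponents. This ideal contains $\operatorname{coker}H_{\mathcal B}(\xi)\cong\operatorname{im}H_{\mathcal B}(f)\neq0$. By maximality of $\mathcal B$ it contains the unit. So $H_{\mathcal B}(\xi^{\otimes n})=0$ for some $n$.

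On the other hand, $H(\xi)$ is an epimorphism, hence so is $H(\xi^{\otimes n})$. Thus the map $\mathbf 1\to\operatorname{cone}(\xi^{\otimes n})$ is zero under $H$ and a monomorphism under $H_{\mathcal B}$. This contradicts Proposition 3.2. ∎

*Proof of Theorem A(1).* Existence is in [B3]. Every object of $\operatorname{mod}\mathcal K$ is the image of some $h(f)$, and it lies in $\mathcal B$ exactly when $H_{\mathcal B}(f)=0$. If $\mathcal B'$ and $\mathcal B$ both lie over $\mathcal P$, Theorem 3.3 gives $\mathcal B'\subseteq\mathcal B$. By maximality they are equal. ∎

*Proof of Corollary 1.1.* Part (1) is immediate from Theorem A.

For (2), the category is generated by the modules $R\wedge G/L_+$ for subgroups $L$. In $G$-spectra, the group $\operatorname{End}((G/L_+)^{\wedge N})$ is generated by spans with transitive apex. There are at most $s|G|^{2N}$ of these, where $s$ is the number of subgroups of $G$. The bound of Lemma 2.1 follows for the generators.

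For (3), let $k=\operatorname{End}(\mathbf 1)$ be the ground field and let $X\in\mathcal C$. The dimension of $\operatorname{End}(X^{\otimes N})$ is at most the length of $(X^\vee\otimes X)^{\otimes N}$, which is at most $C^N$ by moderate growth. Since $k\mathfrak S_N\varepsilon_m$ is simple of dimension $d_m$, the idempotent $\varepsilon_m$ kills $X^{\otimes N}$ for large $m$. Such objects $X$ generate $D^b(\mathcal C)$.

For (4), every object of $\operatorname{Perf}(R)$ is Schur-finite by Lemma 2.3 with $\mathcal J=0$, and a conservative functor detects the vanishing of idempotents. For a stack, pull back to a smooth affine cover. ∎

Balmer proved that a morphism killed by every $H_{\mathcal B}$ is $\otimes$-nilpotent [B3, Theorem 1.1]. With Theorem 3.3 this shows that, for Schur-finite categories, a classification of primes implies a nilpotence theorem.

**Corollary 3.4.** *Suppose all objects of $\mathcal K$ are Schur-finite at all primes. Let $(H_i)$ be Künneth functors such that every prime is the kernel of some $H_i$. If $H_i(f)=0$ for all $i$, then $f$ is $\otimes$-nilpotent.*

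## 4. Finite spectra

We use only one property of tt-fields: for $Z\neq0$, the map $\operatorname{coev}_Z\colon\mathbf 1\to Z\otimes Z^\vee$ is a split monomorphism. Indeed, $Z\otimes\operatorname{coev}_Z$ is split. So the fibre map of $\operatorname{coev}_Z$ is killed by $Z\otimes-$, and is therefore zero. Dually, $\operatorname{ev}_Z$ is a split epimorphism.

*Proof of Theorem B(1).* If $p$ is odd or $n\in\{0,\infty\}$, then $K(n)$ is homotopy commutative. Its homology theory is then a tt-functor to the tt-field of finite-dimensional graded $K(n)_*$-vector spaces.

Now let $p=2$, $0<n<\infty$ and $K=K(n)$. We recall the following from [W, St]. There is a nonzero stable operation $Q=Q_{n-1}$ with $Q^2=0$. Under the Künneth isomorphism it acts as a derivation, and the symmetry of the smash product becomes
$$\tau(x\otimes y)=y\otimes x+v_n\,Qy\otimes Qx. \tag{4.1}$$
So $K_*(-)$ is a Künneth functor to graded $K_*[Q]/(Q^2)$-modules with the symmetry (4.1).

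We first construct a finite spectrum $Z$ such that $K_*Z$ is nonzero and $Q$-acyclic. There are no nonzero phantom maps into $K$, so $Q\ne0$ on $K_*X$ for some finite $X$. Put $m=\dim_{K_*}K_*X$ and $Z=\varepsilon_mX^{\wedge N}$.

Filter $K_*X$ by $QK_*X\subseteq K_*X$. On the associated graded of $(K_*X)^{\otimes N}$, the action (4.1) is the ordinary permutation action. So $K_*Z\neq0$ by (E2). The $Q$-homology of $(K_*X)^{\otimes N}$ is $H(K_*X,Q)^{\otimes N}$, again with the ordinary action. Since $\dim H(K_*X,Q)<m$, (E2) shows that $K_*Z$ is $Q$-acyclic.

Let $B=Z\wedge Z^\vee$ and $u=\operatorname{coev}_Z$. Then $K_*B$ is $Q$-acyclic, so the class $[u]\in K_0B$ equals $Qb$ for some $b$. By (4.1),
$$(1-\tau)(b\otimes b)=v_n\,[u]\otimes[u].$$
Hence $K_*(f)=0$ for the composite
$$f\colon\mathbf 1\xrightarrow{u\wedge u}B\wedge B\longrightarrow\operatorname{cone}(1-\tau).$$

Suppose $F$ is a tt-residue field at $\ker K_*$. Then $FZ\neq0$, so $F(u)$ has a retraction $\rho$. The map $\rho\otimes\rho$ kills $1-\tau$, so it extends over the cone. Thus $F(f)$ is a split monomorphism. Finite spectra are Schur-finite by Theorem A(2), so this contradicts Proposition 3.2 with $H_1=K_*$ and $H_2=h\circ F$. ∎

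## 5. Finite groups

We use the following standard facts [BCR, Be].

* The spectrum of $\operatorname{stmod}(kG)$ is $\operatorname{Proj}H^*(G,k)$, and every closed subset is a support.
* For $E\le G$, the map $\iota_E$ on spectra is finite, and $\operatorname{supp}(\operatorname{Ind}_E^GX)=\iota_E(\operatorname{supp}X)$.
* The images of the $\iota_E$, for $E$ elementary abelian, cover the spectrum.
* For elementary abelian groups, supports are computed by rank varieties.

### 5.1 Existence

If $|E|=p$, every nonzero object of $\operatorname{stmod}(kE)$ has a summand of dimension prime to $p$. So $\operatorname{stmod}(kE)$ is a tt-field.

If $p=2$, localize $\operatorname{stmod}(kE)$ at its generic point. The result is generated by its unit, whose graded endomorphism ring is the graded fraction field of the polynomial ring $H^*(E,k)$. Every object is therefore a sum of shifts of the unit, and this is a tt-field.

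In both cases, restriction from $G$ gives a tt-residue field at $\eta_E$.

### 5.2 Reduction to an elementary abelian subgroup

Suppose $F\colon\operatorname{stmod}(kG)\to\mathcal F$ is a tt-residue field at $\mathcal P$. Choose an elementary abelian subgroup $E$ minimal with $\mathcal P\in\operatorname{im}\iota_E$, and a point $\mathfrak q$ with $\iota_E(\mathfrak q)=\mathcal P$. By minimality, for every proper subgroup $D<E$,
$$F(k(G/D))=0\qquad\text{and}\qquad\mathfrak q\notin\operatorname{supp}k(E/D).\tag{5.1}$$

**Lemma 5.1.** *Let $Z$ be a $kE$-module with $\mathfrak q\in\operatorname{supp}Z$. There is an additive symmetric monoidal functor $T\colon\operatorname{stmod}(kE)\to\mathcal L$, where $\mathcal L$ is additive and $\operatorname{End}_{\mathcal L}(\mathbf 1)$ is a local ring, such that:*

1. *$\operatorname{Hom}(TX,T-)$ and $\operatorname{Hom}(T-,TX)$ send triangles to long exact sequences, for all $X$;*
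2. *$TX=0$ whenever $\mathfrak q\notin\operatorname{supp}X$;*
3. *$T(\operatorname{coev}_Z)$ is a split monomorphism.*

*Proof.* The map $\operatorname{coev}_{Z\otimes Z'}$ factors through $\operatorname{coev}_Z$. So, after tensoring $Z$ with a suitable module, we may assume $\operatorname{supp}Z=\overline{\{\mathfrak q\}}$.

The functor $\operatorname{Ind}=\operatorname{Ind}_E^G$ is right adjoint to restriction, hence lax symmetric monoidal. Therefore
$$\Gamma(X)=\operatorname{Hom}_{\mathcal F}(\mathbf 1,F\operatorname{Ind}X)$$
is a lax symmetric monoidal homological functor. Let $\mathcal L_0$ have the $kE$-modules as objects, and morphism groups $\Gamma(X^\vee\otimes Y)$. It is symmetric monoidal, and the canonical functor to it satisfies (1).

Since $F\operatorname{Ind}Z\ne0$, its evaluation map splits. That map is the image under $F$ of
$$\operatorname{Ind}Z^\vee\otimes\operatorname{Ind}Z\to\operatorname{Ind}(Z^\vee\otimes Z)\to\operatorname{Ind}k\xrightarrow{\epsilon}k,$$
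where $\epsilon$ is the augmentation. So the image of $\Gamma(\operatorname{ev}_Z)$ contains an element $t$ of the commutative ring $\Gamma(k)$ with $F(\epsilon)\,t=1$. In particular $\Gamma(k)\neq0$.

We claim that $t$ is not nilpotent. Let $\eta\colon k\to\operatorname{Ind}k$ be the unit, and write $\eta\epsilon$ as a sum over double cosets. The terms indexed by $g\in N_G(E)/E$ are algebra automorphisms of $\operatorname{Ind}k$. The others factor through modules $k(G/D)$ with $D<E$, which $F$ kills by (5.1). Hence
$$1=F(\eta\epsilon)\,t=\sum_{g\in N_G(E)/E}g(t)\quad\text{in }\Gamma(k),$$
and the claim follows.

Obtain $\mathcal L$ by localizing the morphism groups of $\mathcal L_0$ at a prime of $\Gamma(k)$ not containing $t$. Property (1) persists. The map $T(\operatorname{ev}_Z)$ now splits, which gives (3) by duality.

Suppose $\mathfrak q\notin\operatorname{supp}X$. Then $\operatorname{supp}(X\otimes Z)$ consists of proper specializations of $\mathfrak q$. None of these lies over $\mathcal P$, because $\iota_E$ is finite. So $\Gamma(X\otimes Z\otimes-)=0$, and $T(X\otimes Z)=0$. By (3), $TX=0$. ∎

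Let $X\xrightarrow{u}Y\xrightarrow{v}W\xrightarrow{w}\Sigma X$ be a triangle. By (1), the following are equivalent: $Tw=0$; $Tu$ is a split monomorphism; $Tv$ is a split epimorphism. In that case $TY\cong TX\oplus TW$. Likewise, if $TW=0$ then $Tu$ is invertible.

### 5.3 For odd $p$, the group $E$ has order $p$

Suppose instead that there are linearly independent $x_1,x_2\in\operatorname{Hom}(E,\mathbb F_p)\subseteq H^1(E,k)$. Let $M$ have basis $e_1,e_2,z$, where the $e_i$ are fixed and
$$gz=z+x_1(g)e_1+x_2(g)e_2 .$$
For $0\ne x\in\operatorname{Hom}(E,\mathbb F_p)$, let $V_x$ be the extension of $k$ by $k$ with class $x$. Then $S^{p-1}V_x\cong k(E/\ker x)$.

The nonzero module $Z=S^{p-2}M$ is killed by $\operatorname{rad}(kE)^{p-1}$. It is therefore not free over any cyclic shifted subgroup, so it has full support. Take $T$ as in Lemma 5.1 for this $Z$. By (5.1),
$$T(S^{p-1}V_x)=0\quad\text{for all }x\neq0.\tag{5.2}$$
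For $i<p$, the functor $S^i$ is cut out by an idempotent, so it commutes with $T$. We write $e_i$ and $x_i$ also for their images under $T$.

*Step 1: $e_2\colon\mathbf 1\to TM$ splits.* Consider the exact sequence
$$0\to S^{p-2}M\xrightarrow{\cdot e_2}S^{p-1}M\to S^{p-1}V_{x_1}\to0 .$$
By (5.2), $T$ inverts its first map. That map factors through $e_2\otimes Z$, so $T(e_2\otimes Z)$ is a split monomorphism. By property (3), so is $T(e_2\otimes\operatorname{coev}_Z)$, which factors through $e_2$.

Choose $\rho\colon TM\to\mathbf 1$ with $\rho e_2=1$, and put $c=\rho e_1$. Since $x_1e_1+x_2e_2=0$ in $H^1(E,M)$, we get
$$cx_1+x_2=0.\tag{5.3}$$

*Step 2: $\rho^{\otimes p}$ factors through $T(S^pM)$.* Consider the exact Koszul complex
$$0\to\Lambda^3M\otimes S^{p-3}M\xrightarrow{d_3}\Lambda^2M\otimes S^{p-2}M\xrightarrow{d_2}M\otimes S^{p-1}M\xrightarrow{d_1}S^pM\to0 .$$
We have $\Lambda^3M\cong k$. Composing $d_3$ with $\Lambda^2M\to\Lambda^2(M/ke_2)\cong k$ gives, up to sign, multiplication by $e_2$ from $S^{p-3}M$ to $S^{p-2}M$.

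By Step 1, $TM=\mathbf 1\oplus M'$ in the idempotent completion of $\mathcal L$. There this multiplication is the split inclusion
$$\bigoplus_{j\le p-3}S^jM'\to\bigoplus_{j\le p-2}S^jM'.$$
So $Td_3$ is a split monomorphism. Hence $T(\Lambda^2M\otimes S^{p-2}M)\to T(\ker d_1)$ is a split epimorphism.

The $\mathfrak S_p$-invariant map $\rho^{\otimes p}$ induces a map $T(M\otimes S^{p-1}M)\to\mathbf 1$. This kills $Td_2$, because $d_2$ is induced by $1-(12)$ on split quotients of $M^{\otimes p}$. It therefore vanishes on $T(\ker d_1)$. By property (1), it factors through a map $\bar\rho\colon T(S^pM)\to\mathbf 1$.

*Step 3: the contradiction.* Since $x_i(g)\in\mathbb F_p$, we have
$$gz^p=z^p+x_1(g)e_1^p+x_2(g)e_2^p .$$
So $x_1e_1^p+x_2e_2^p=0$ in $H^1(E,S^pM)$. Applying $\bar\rho$ gives $c^px_1+x_2=0$. Together with (5.3), this yields
$$\prod_{j\in\mathbb F_p}(c-j)\cdot x_1=0 .$$
In the local ring $\operatorname{End}(\mathbf 1)$, at most one of these factors is a non-unit. So $(c-j)x_1=0$ for some $j\in\mathbb F_p$. By (5.3), $T$ kills the nonzero class $x=jx_1+x_2$. Then $\mathbf 1$ is a retract of $TV_x$, hence of $T(S^{p-1}V_x)$. This contradicts (5.2).

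### 5.4 For $p=2$, the point $\mathfrak q$ is generic

Write $H^*(E,k)=k[x_1,\dots,x_r]$, where the $x_i$ form a basis of $H^1(E,\mathbb F_2)$, and view $\mathfrak q$ as a homogeneous prime ideal. By (5.1), it contains no nonzero element of $H^1(E,\mathbb F_2)$. Suppose $\mathfrak q\ne0$.

Let $\operatorname{Sq}_1f=f\smile_1f$. This operation is additive and Frobenius-semilinear, and satisfies
$$\operatorname{Sq}_1(ff')=f^2\operatorname{Sq}_1f'+f'^2\operatorname{Sq}_1f,\qquad\operatorname{Sq}_1x_i=x_i .$$
Hence $\operatorname{Sq}_1f=\sum_ix_i(\partial f/\partial x_i)^2$.

**Lemma 5.2.** *Some homogeneous $f\in\mathfrak q$ has $\operatorname{Sq}_1f\notin\mathfrak q$.*

*Proof.* Let $L$ be the fraction field of $H^*(E,k)/\mathfrak q$, and let $a_i\in L$ be the image of $x_i$. The gradients of homogeneous elements of $\mathfrak q$ span
$$N=\Big\{n\in L^r:\ \textstyle\sum n_i\,da_i=0\text{ in }\Omega_{L/k}\Big\}.$$
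Since $k$ is perfect, $\dim\Omega_{L/k}=\operatorname{trdeg}_kL<r$. So $N\ne0$.

If the lemma fails, then $\sum a_in_i^2=0$ for all $n\in N$. Differentiating gives $\sum n_i^2\,da_i=0$, so $N$ is stable under squaring coordinates. Choose a nonzero $n\in N$ of minimal support, with one coordinate equal to $1$. Then $(n_i^2-n_i)_i\in N$ has smaller support, so it is zero and $n\in\mathbb F_2^r$. Now $\sum n_ia_i=0$, that is, $\sum n_ix_i\in\mathfrak q$. This is a contradiction. ∎

Fix such an $f$, of degree $d$, and put $g=\operatorname{Sq}_1f$. Form a triangle
$$\Sigma^{-d}k\xrightarrow{f}k\xrightarrow{i}Z\xrightarrow{j}\Sigma^{1-d}k .$$
We need the following known formula (compare [La, St]), in which suspensions are omitted:
$$f\cdot\mathrm{id}_Z=i\,g\,j.\tag{5.4}$$

Here is a proof. Represent $f$ by a chain map $P\to k$, where $P$ is a shifted projective resolution of $k$. Then $Z=\operatorname{cone}(f)$ and $P\otimes Z=\operatorname{cone}(1\otimes f\colon P\otimes P\to P)$. The map $f\otimes Z$ between these cones has components $(f\otimes1,\,f)$. The map with components $(1\otimes f,\,f)$ is null-homotopic via $\mathrm{id}_P$. So $f\otimes Z$ is homotopic to $(f\otimes1+1\otimes f,\,0)$. Choose a homotopy $s$ from the identity of $P\otimes P$ to the swap. The homotopy $(1\otimes f)s$ then changes our map into $i\circ(f\otimes f)s\circ j$. The cocycle $(f\otimes f)s$ represents $f\smile_1f$, which proves (5.4).

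Since $f\in\mathfrak q$, we can take $T$ as in Lemma 5.1 for this $Z$. It factors through the localization of $\operatorname{stmod}(kE)$ at $\mathfrak q$, where we now work. There $x_1$ identifies $\Sigma\mathbf 1$ with $\mathbf 1$, the element $g$ is a unit, and $Z^\vee\cong Z$.

By (5.4), $Z\otimes Z$ is the cone of the composite $Z\xrightarrow{gj}\mathbf 1\xrightarrow{i}Z$. The octahedral axiom gives a triangle
$$\mathbf 1\to Z\otimes Z\to\mathbf 1\xrightarrow{\,g^{-1}f^2\,}\Sigma\mathbf 1 .$$
Since $ji=0$, (5.4) also gives $f^2\cdot\mathrm{id}_Z=0$. By property (3), $T(f^2)=0$. Thus $U=TZ$ satisfies $U\otimes U^\vee\cong\mathbf 1\oplus\mathbf 1$, and its coevaluation is split.

Let $R=\operatorname{End}_{\mathcal L}(\mathbf 1)$, a local ring. Then $\operatorname{End}(U)$ is a free $R$-module with a basis of the form $1,b$, so it is commutative. Because $U\otimes U^\vee$ is a sum of copies of $\mathbf 1$,
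$$\operatorname{End}(U\otimes U)=\operatorname{End}(U)\otimes_R\operatorname{End}(U),$$
which is also commutative. But the swap lies in this ring and conjugates $b\otimes1$ to $1\otimes b\neq b\otimes1$. This contradiction shows $\mathfrak q=0$, and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

Put $q=p^r$ and $\mathcal K=\operatorname{stmod}(kE)$. We use standard facts on tilting modules [J]. Let $\mathcal T$ be the category of tilting $SL_2$-modules modulo the tensor ideal generated by $S^{q-1}V$.

By [BEO, C1], $\mathrm{Ver}=\mathrm{Ver}_{q}$ is a finite symmetric tensor category containing $\mathcal T$ as a full symmetric monoidal subcategory. Its indecomposable projectives are the tilting modules $T(i)$ with $p^{r-1}-1\le i\le q-2$. The first of these is the Steinberg module
$$\mathrm{St}=\bigotimes_{j=0}^{r-2}S^{p-1}(V^{(j)}),$$
where $(j)$ denotes Frobenius twist.

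**Step 1: embedding $E$ in $SL_2$.** Fix generators $g_1,\dots,g_r$ of $E$, and write $a=[a_1:\dots:a_r]$ in rank variety coordinates. By hypothesis the $a_i$ are $\mathbb F_p$-independent. By the Moore determinant, the vectors $(a_i^{p^{-l}})_i$ for $0\le l<r$ form a basis of $k^r$. So we can choose $\lambda\in k^r$ such that
$$b_l:=\sum_ia_i^{p^{-l}}\lambda_i$$
is $0$ for $0\le l<r-1$, and is $1$ for $l=r-1$.

The pairing of $(a_i^{p^{-l}})_i$ with $(\lambda_i^{p^j})_i$ is $b_{l+j}^{p^j}$. For $0\le l,j<r$ this is an invertible anti-triangular matrix. So the vectors $(\lambda_i^{p^j})_i$ for $0\le j<r$ also form a basis, and the $\lambda_i$ are $\mathbb F_p$-independent.

Let $V$ have basis $e,z$, and embed $E$ in $SL_2$ by $g_ie=e$ and $g_iz=z+\lambda_ie$. An element $\sum c_i(g_i-1)$ acts freely on $S^{p-1}(V^{(j)})$ exactly when $\sum c_i\lambda_i^{p^j}\ne0$. Hence $\operatorname{supp}\mathrm{St}=\{a\}$.

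Identify $S^iV$ with the polynomials of degree at most $i$ in $z/e$, on which $E$ acts by translations. Then $(S^iV)^E$ is one-dimensional for $i<q$, and $S^{q-1}V\cong kE$. So restriction defines a symmetric monoidal functor $\mathcal T\to\mathcal K$.

**Step 2: the functor.** Objects of $\mathrm{Ver}$ are the same as linear functors from its projectives, contravariantly, to finite-dimensional vector spaces. Define a homological functor $H\colon\mathcal K\to\mathrm{Ver}$ by
$$\operatorname{Hom}_{\mathrm{Ver}}(P,HM)=\operatorname{Hom}_{\mathcal K}(P,M)\qquad(P\text{ projective in }\mathrm{Ver}).$$
The tensor product of morphisms makes $H$ lax symmetric monoidal. So $A=H(k)$ is a commutative algebra, and $H$ takes values in $A$-modules. Duality gives the projection formula
$$T\otimes HM\cong H(T\otimes M)\qquad(T\in\mathcal T).\tag{6.1}$$
In particular $HT=T\otimes A$. Since $H(\mathrm{St})\neq0$, we have $A\neq0$.

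Let $\pi\colon V\to k$ be the $E$-map with $\pi(e)=0$ and $\pi(z)=1$. It defines a map $V\to A$, hence an algebra map $\operatorname{Sym}(V)\to A$. We claim that this is onto.

Let $P$ be an indecomposable projective of $\mathrm{Ver}$, viewed as a tilting module. Its dual is filtered by modules $S^iV$ with $i<q$, and $S^iV$ occurs $\dim\operatorname{Hom}_{SL_2}(P,S^iV)$ times. By Step 1,
$$\dim\operatorname{Hom}_E(P,k)\le\sum_i\dim\operatorname{Hom}_{SL_2}(P,S^iV).$$
Composition with $\pi^i\colon S^iV\to k$ embeds $\operatorname{Hom}_{SL_2}(P,S^iV)$ in $\operatorname{Hom}_E(P,k)$, because every nonzero $SL_2$-submodule of $S^iV$ contains $z^i$. The images have distinct weights, so by the inequality they span. Each map $P\to S^iV$ lifts to $V^{\otimes i}$, since the kernel of $V^{\otimes i}\to S^iV$ has a good filtration. This proves the claim.

The ideal $\mathfrak m=VA$ is nilpotent, because $\pi^{\otimes(q-1)}$ factors through $S^{q-1}V\cong kE$. Hence $A/\mathfrak m=\mathbf 1$.

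**Step 3: tops and socles.** Let $\omega=e\otimes z-z\otimes e\colon\mathbf 1\to V\otimes V$. For a $\operatorname{Sym}(V)$-module $N$ with action $\beta$, form the complex
$$C(N)\colon\quad N\xrightarrow{\ (1\otimes\beta)(\omega\otimes1)\ }V\otimes N\xrightarrow{\ \beta\ }N .$$
It is a complex because the image of $\omega$ in $\mathrm{Ver}$ is the image of $1-\tau$. The cokernel on the right is $\operatorname{top}N=N/VN$. The first map is the mate of $\beta$, so its kernel is $\operatorname{soc}N$, the largest subobject killed by $V$. A nonzero $A$-module has nonzero top and socle, as $\mathfrak m$ is nilpotent.

Apply $H(-\otimes M)$ to the triangle $k\xrightarrow{e}V\xrightarrow{\pi}k\to\Sigma k$. Since $e=(1\otimes\pi)\omega$, we obtain, naturally in $M$:
$$C(HM)\text{ is exact in the middle},\qquad\operatorname{top}HM\cong\operatorname{soc}H\Sigma M.\tag{6.2}$$

Let $J$ be the kernel of $\operatorname{Sym}(V)\to A$. By (6.2) with $M=k$, the long exact homology sequence embeds $\operatorname{top}J$ in the kernel of $\operatorname{top}\operatorname{Sym}(V)\to\operatorname{top}A$. That kernel is zero. So $J=VJ$, and $J=0$ by the grading of $\operatorname{Sym}(V)$. Thus $A=\operatorname{Sym}(V)$.

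**Step 4: the Künneth formula.** Let $P$ be projective in $\mathrm{Ver}$ and $M\in\mathcal K$. By (6.1),
$$P':=\operatorname{top}H(P\otimes M)=P\otimes\operatorname{top}HM$$
is projective. A lift $P'\to H(P\otimes M)$ of its identity is a morphism $\varphi\colon P'\to P\otimes M$ in $\mathcal K$, and $H\varphi$ is an isomorphism on tops. So $H\varphi$ is onto. By (6.2), $H\Sigma\varphi$ is an isomorphism on socles, so it is injective.

The cone $W$ of $\varphi$ therefore has $HW=0$. By (6.2), $H\Sigma^iW=0$ for all $i\in\mathbb Z$. But $k$ generates $\mathcal K$, so $W$ lies in the thick subcategory generated by $P$ and $P'$. Hence $W=0$, and
$$P\otimes M\cong P'\quad\text{in }\mathcal K.\tag{6.3}$$
This is the conjecture of Coulembier and Flake mentioned in the introduction.

By (6.1) and (6.3), the map $HM\otimes_AHM'\to H(M\otimes M')$ becomes invertible after tensoring with $P$. For $P\neq0$ that operation is exact and faithful. So $H$ is a Künneth functor to the category $\operatorname{mod}A$ of $A$-modules in $\mathrm{Ver}$.

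By (6.1) and (6.3) again, $HM=0$ exactly when $\mathrm{St}\otimes M=0$. So the kernel of $H$ is the prime $a$.

**Step 5: the residue field.** Extend $H$ to an exact symmetric monoidal functor $\hat H\colon\operatorname{mod}\mathcal K\to\operatorname{mod}A$. The modules $HP=P\otimes A$ are projective generators of $\operatorname{mod}A$, and
$$\operatorname{Hom}_A(HP,HM)=\operatorname{Hom}_{\mathcal K}(P,M).$$
So $HP\mapsto h(P)$ extends to a left adjoint of $\hat H$ with invertible unit. An exact functor with a fully faithful adjoint is a Serre quotient. Hence $\operatorname{mod}\mathcal K/\ker\hat H\simeq\operatorname{mod}A$.

A nonzero Serre $\otimes$-ideal of $\operatorname{mod}A$ contains a nonzero module $X$ killed by $\mathfrak m$. It then contains $X\otimes X^\vee$, hence $A/\mathfrak m$, hence every module. So $\ker\hat H$ is a homological prime over $a$, and by Theorem A it is the only one. ∎

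Every point of $\operatorname{stmod}(kG)$ comes, after extending scalars, from a pair $(E,a)$ as in Theorem C. Composing $H$ with restriction therefore gives a symmetric monoidal substitute for the $\pi$-point at every point of every finite group.

## References

[B1] P. Balmer, *Tensor triangular geometry*, Proc. ICM 2010, vol. II.

[B2] P. Balmer, *Spectra, spectra, spectra*, Algebr. Geom. Topol. 10 (2010).

[B3] P. Balmer, *Nilpotence theorems via homological residue fields*, Tunis. J. Math. 2 (2020).

[BC] P. Balmer, J. C. Cameron, *Computing homological residue fields in algebra and topology*, Proc. AMS 149 (2021).

[BKS] P. Balmer, H. Krause, G. Stevenson, *Tensor-triangular fields: ruminations*, Selecta Math. 25 (2019).

[BHR] T. Barthel, L. Hyslop, M. Ramzi, *Geometric points in tensor triangular geometry*, arXiv:2603.25664.

[Be] D. Benson, *Representations and Cohomology II*, Cambridge University Press.

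[BCR] D. Benson, J. Carlson, J. Rickard, *Thick subcategories of the stable module category*, Fund. Math. 153 (1997).

[BEO] D. Benson, P. Etingof, V. Ostrik, *New incompressible symmetric tensor categories in positive characteristic*, Duke Math. J. 172 (2023).

[CS] J. C. Cameron, G. Stevenson, *Homological residue fields as comodules over coalgebras*, arXiv:2109.10827.

[C1] K. Coulembier, *Monoidal abelian envelopes*, Compos. Math. 157 (2021).

[C2] K. Coulembier, *Another counterexample to the Nerves of Steel Conjecture*, arXiv:2609.03489.

[CF1] K. Coulembier, J. Flake, *Towards higher Frobenius functors for symmetric tensor categories*, arXiv:2405.19506.

[CF2] K. Coulembier, J. Flake, *The Benson–Etingof–Ostrik conjecture for finite tensor categories*, arXiv:2610.04096.

[D] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).

[H] L. Hyslop, *A nilpotence theorem for rational rigid 2-rings of moderate growth*, arXiv:2605.24637.

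[J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.

[La] M. Langer, *Dyer–Lashof operations on Tate cohomology of finite groups*, Algebr. Geom. Topol. 12 (2012).

[Lat] V. N. Latyshev, *On Regev's theorem on identities in a tensor product of PI-algebras*, Uspekhi Mat. Nauk 27 (1972).

[O] OpenAI, *Fiber functors for finite symmetric tensor categories in positive characteristic*, preprint, 2026, github.com/openai/math.

[R] D. Ravenel, *Nilpotence and Periodicity in Stable Homotopy Theory*, Princeton University Press, 1992.

[Sh] A. Sherman, *Semi-exact functors and the conjecture of Coulembier and Flake*, arXiv:2611.24471.

[St] N. Strickland, *Products on MU-modules*, Trans. AMS 351 (1999).

[W] U. Würgler, *Commutative ring-spectra of characteristic 2*, Comment. Math. Helv. 61 (1986).
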